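\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fX}{\mathfrak X}
\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
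\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Bounded normal crossing degenerations and $K$-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $K$-stability threshold of a polarized manifold is computed, up to any given error, by smooth test configurations with reduced simple normal crossing central fibre whose exponent and weights are bounded in terms of the error and the Hilbert polynomial. The same holds for Donaldson's lower bound for the Calabi energy. As an application, uniform $K$-stability is Zariski open in smooth polarized families, and it is decided by a bounded family of such test configurations.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of $K$-stability, introduced by Tian \cite{Ti} and Donaldson \cite{Do1}, is to decide by algebraic means whether a polarized manifold carries a K\"ahler metric of constant scalar curvature (cscK). It is a condition on all equivariant degenerations of the manifold, and these are hard to control for two reasons.

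The first is that they can be arbitrarily singular. The second is that they take place in projective spaces of arbitrarily large dimension, so that they do not form a bounded family. Because of this, even the Zariski openness of the stable locus, which is elementary in geometric invariant theory, has remained a problem for general polarizations. In this paper we control singularities and size at the same time.

We begin with the definitions.

\begin{defn}\label{def:main}
Let $(X,L)$ be a polarized manifold, that is, a connected complex projective manifold of dimension $n\ge1$ with an ample line bundle.
\begin{enumerate}
\item A \emph{test configuration} $(\cX,\cL)$ is a flat projective $\CC^*$-equivariant family $\cX\to\Aff^1$, with a linearized relatively ample $\QQ$-line bundle, whose fibre over $1$ is $(X,L)$. For $m$ large and divisible, the mean of the weights on $H^0(\cX_0,m\cL)$ is $F_0m+F_1+O(m^{-1})$. The \emph{Donaldson--Futaki invariant} is $\DF=-2F_1$.
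\item The distribution of these weights, divided by $m$, converges to a probability measure $\nu$. We write $J$ for the maximum of its support minus its mean, and $\|\cdot\|$ for its standard deviation. The test configuration is \emph{nontrivial} if $J>0$. The \emph{threshold} of $(X,L)$ is
\[
\sigma(X,L)=\inf \frac{\DF(\cX,\cL)}{J(\cX,\cL)},
\]
the infimum being over nontrivial test configurations. The manifold is \emph{$K$-semistable} if $\sigma\ge0$, and \emph{uniformly $K$-stable} if $\sigma>0$.
\item A test configuration is \emph{snc} if $\cX$ is smooth and $\cX_0$ is a reduced simple normal crossing divisor. It has \emph{size at most $N$} if, for some positive integer $r\le N$, $r\cL$ is a linearized relatively very ample line bundle and the weights on $H^0(\cX_0,r\cL)$ lie in $[-N,N]$.
\end{enumerate}
\end{defn}

A test configuration of size at most $N$ comes from a one-parameter subgroup of $GL(H^0(X,rL))$, where $r\le N$, with weights in $[-N,N]$. Its central fibre has at most $N^nL^n$ components.

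Arezzo, Della Vedova and La Nave \cite[Theorems 1.2 and 1.3]{ADL} proved that snc test configurations suffice to check $K$-semistability. (Their invariant is $F_1$, so their signs are opposite to ours.) They apply semistable reduction to a given test configuration and perturb the polarization, so the size of the result depends on the test configuration one starts from. For anticanonically polarized Fano varieties much more is now known. Li and Xu \cite{LX} reduced to special test configurations, and Blum, Liu and Xu \cite{BLX} obtained boundedness from the theory of complements. For general polarizations, the strongest approximation theorem we know is that of Trusiani \cite{Tr}. It approximates every non-Archimedean metric of finite energy by test configurations, with convergence of the Mabuchi functional, but it does not bound their size. Our main result supplies a bound, for every polarization.

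\begin{thm}\label{thm:main}
For every polynomial $\chi$ and every $\eps>0$ there is an integer $N=N(\chi,\eps)$ with the following property. Every polarized manifold with Hilbert polynomial $\chi$ has a nontrivial snc test configuration $(\cX',\cL')$ of size at most $N$ such that
\[
\frac{\DF(\cX',\cL')}{J(\cX',\cL')}\le \frac{\DF(\cX,\cL)}{J(\cX,\cL)}+\eps
\]
for all its nontrivial test configurations $(\cX,\cL)$.
\end{thm}

For one manifold at a time this follows from the argument of \cite{ADL}. The point is that $N$ does not depend on the manifold.

The proof rests on an effective estimate. Let $a$ be a positive integer such that
\begin{equation}\label{eq:a}
aL \text{ is very ample, and } aL+K_X,\ aL-K_X \text{ are ample.}
\end{equation}
To each chain of $(n+1)L^nk^{2n+2}$ subspaces of $H^0(X,(k^2-ak)L)$ we attach a test configuration by taking a log canonical model (Definition \ref{def:level}). We call it an \emph{adjoint test configuration of level $k$}.

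\begin{thm}\label{thm:effective}
There is a constant $C$, depending only on $n$ and $a$, such that for every integer $k\ge C$ some nontrivial adjoint test configuration of level $k$ satisfies
\[
\frac{\DF}{J}\le\sigma(X,L)+\frac Ck .
\]
\end{thm}

Adjoint test configurations also behave well when the manifold specializes. Together with boundedness, this gives the following.

\begin{thm}\label{thm:open}
Let $(\fX,L)\to S$ be a smooth projective family of polarized manifolds over a scheme of finite type over $\CC$. Then $s\mapsto\sigma(X_s,L_s)$ is lower semicontinuous in the Zariski topology of $S(\CC)$. In particular, uniform $K$-stability is a Zariski open condition.
\end{thm}

\begin{cor}\label{cor:finite}
For every $\chi$ there are $\delta>0$ and $N$ such that a polarized manifold with Hilbert polynomial $\chi$ is uniformly $K$-stable if and only if $\DF>\delta J$ for all its nontrivial snc test configurations of size at most $N$.
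\end{cor}

The proofs of these results are algebraic. Their meaning for metrics comes from the uniform Yau--Tian--Donaldson correspondence: $(X,L)$ is uniformly $K$-stable if and only if $\mathrm{Aut}(X,L)$ is finite and $c_1(L)$ contains a cscK metric. The ``if'' part is in \cite{BDL,BHJ2}. The ``only if'' part is Trusiani's theorem \cite{Tr}, which builds on \cite{CC,Li}; see also \cite{BJ3,DZ1}. Hence Theorem \ref{thm:open} implies at once:

\begin{cor}\label{cor:csck}
In a smooth projective family of polarized manifolds, the fibres that have finite automorphism group and admit a cscK metric form a Zariski open set.
\end{cor}

Dervan \cite{De} showed that this set is a countable intersection of Zariski open sets. Zariski openness was known in the Fano case \cite{Do3,Od,BL}, under a priori bounds on the metrics \cite{Do3}, and for surfaces with bounded Sobolev constant \cite{ZZ}.

There is a parallel statement for the normalization used by Donaldson \cite{Do2}. Put
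\[
\Psi(X,L)=\max\Big\{0,\ \sup\frac{-\DF(\cX,\cL)}{\|(\cX,\cL)\|}\Big\},
\]
the supremum being over nontrivial test configurations. This is a lower bound for the suitably normalized Calabi functional, and Hisamoto \cite{Hi} has proved that it is the infimum when $(X,L)$ is $K$-unstable. By \cite[Theorem 1.5]{ADL} the supremum may be restricted to snc test configurations. We improve this as follows.

\begin{thm}\label{thm:calabi}
The constants in Theorems \ref{thm:main} and \ref{thm:effective} can be chosen so that every $K$-unstable $(X,L)$ has
\begin{enumerate}
\item for each $k\ge C$, a nontrivial adjoint test configuration of level $k$ with $-\DF/\|\cdot\|\ge\Psi(X,L)-C/k$;
\item a nontrivial snc test configuration of size at most $N(\chi,\eps)$ with $-\DF/\|\cdot\|\ge\Psi(X,L)-\eps$.
\end{enumerate}
Moreover, $\Psi$ is Zariski upper semicontinuous in smooth projective families of polarized manifolds.
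\end{thm}

The number $N$ comes from Noetherian induction and is not explicit. We do not prove that it can be taken independent of $\eps$, nor that $K$-semistability is Zariski open.

Several ingredients come from earlier work. The envelope in Proposition \ref{prop:adjoint} was introduced by Xia \cite{Xia}. Darvas and Zhang \cite{DZ1,DZ2} studied it through their log discrepancy models and used it to regularize the entropy. Approximation by multiplier ideals, with an error controlled by the log discrepancy, is used as in \cite{BBJ}. Lowering the Donaldson--Futaki invariant by the minimal model program is the idea of \cite{LX}, and moving the polarization in the direction of $K_X$ is central to \cite{BJ2}. The plan of proving semicontinuity by uniform approximation and specialization of filtrations is that of Blum and Liu \cite{BL}. What we add is the observation that the envelope is an honest test configuration when the input is semipositive for $L-tK_X$. Forcing this semipositivity has a cost that we can bound uniformly (Proposition \ref{prop:approx}), and it lets us compare fibres by extending pluricanonical forms (Proposition \ref{prop:special}).

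Section \ref{sec:adjoint} contains the construction and the main estimate. The theorems are proved in Section \ref{sec:applications}.

\section{Approximation of the Donaldson--Futaki invariant by adjoint test configurations}\label{sec:adjoint}

Fix $(X,L)$ and $a$ as in \eqref{eq:a}. Put $V=L^n$ and $\mu=-nK_X\cdot L^{n-1}/V$, so that $|\mu|\le na$. The letter $C$ denotes positive constants depending only on $n$ and $a$.

Let $\tau$ be the coordinate on $\Aff^1\subset\PP^1$. A \emph{model} is a normal projective variety $\cY$ with an equivariant birational morphism $\rho:\cY\to X\times\PP^1$ that is an isomorphism away from $\tau=0$. It is \emph{log smooth} if $\cY$ is smooth and $\cY_{0,\red}$ has simple normal crossings. A \emph{vertical divisor} is a $\QQ$-Cartier $\QQ$-divisor supported on the fibre $\cY_0$ of a model. We identify divisors with their pull-backs, and a rational number $c$ with $c\cY_0$. We write $D\le D'$ if $D'-D$ is effective.

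A \emph{flag ideal} is an invariant ideal $\fa$ on $X\times\Aff^1$ containing a power of $\tau$. On a high enough model it becomes $\cO(-Z(\fa))$ for a vertical divisor $Z(\fa)\ge0$.

For a log smooth model put
\[
A_\cY=K_{\cY/X\times\PP^1}+\cY_{0,\red}-\cY_0 .
\]
Since snc pairs are log canonical, $A_\cY\ge0$, and $A_{\cY'}-A_\cY$ is effective and exceptional over $\cY$ whenever $\cY'$ dominates $\cY$. The coefficient of $A_\cY$ along the strict transform of $X\times\{0\}$ is zero.

For an ample $\QQ$-divisor $\Lambda$ on $X$, let $\cH(\Lambda)$ be the set of vertical divisors $D$ such that $\Lambda+D$ is semiample over $\PP^1$. Note that $\cH(\Lambda)\subset\cH(\Lambda')$ if $\Lambda'-\Lambda$ is ample. We use the following standard facts, for which we refer to \cite[\S\S2, 3, 5--7]{BHJ}.

\begin{enumerate}
\item[(F1)] Passing to the relative ample model identifies $\cH(\Lambda)$ with the set of normal test configurations of $(X,\Lambda)$. Normalizing a test configuration preserves $\nu$ and does not increase $\DF$.

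\item[(F2)] A vertical divisor $D\le0$ lies in $\cH(\Lambda)$ if and only if $D=-Z(\fb)/r$ for a flag ideal $\fb$ such that $\fb\otimes\cO(r\Lambda)$ is globally generated on $X\times\Aff^1$. One can take $\fb=\rho_*\cO(rD)$ with $r$ divisible. If also $D+c\ge0$, then $\tau^{rc}\in\fb$, and therefore $\Lambda+D+c$ is nef.

\item[(F3)] For $D\in\cH(\Lambda)$ and an integer $\lambda$, let $\cF_D^\lambda H^0(X,m\Lambda)$ be the space of $u$ such that $\tau^{-\lambda}u$ is a section of $m(\Lambda+D)$ over $\Aff^1$. This filtration is multiplicative. Its jumping numbers are the weights that define $\nu=\nu_{\Lambda,D}$, and the mean of $\nu$ is $(\Lambda+D)^{n+1}/((n+1)\Lambda^n)$. The maximum of the support of $\nu$, written $\max D$, is the least $c$ with $D\le c$. It equals the coefficient of $D$ along the strict transform of $X\times\{0\}$. Finally $\|D\|\ge c_nJ(D)$, where $c_n>0$ depends only on $n$.

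\item[(F4)] For $D\in\cH(L)$ and $G$ vertical, put $\langle G,D\rangle=G\cdot(L+D)^n/V$. On any log smooth model carrying $D$, define
\[
E(D)=\frac{(L+D)^{n+1}}{(n+1)V},\qquad R(D)=\frac{K_X\cdot(L+D)^n}{V},\qquad H(D)=\langle A_\cY,D\rangle,
\]
and $M=H+R+\mu E$. Then $J(D)=\max D-E(D)$, and
\[
\DF(D)=\frac{K_{\cY/\PP^1}\cdot(L+D)^n}{V}+\mu E(D)\ge M(D),
\]
with equality if the central fibre is reduced.

\item[(F5)] The functionals $M$, $J$ and $\|\cdot\|$ do not change when a constant is added to $D$. They are multiplied by $d$ under the normalized base change $\tau\mapsto\tau^d$, which makes the central fibre reduced when $d$ is divisible enough.

\item[(F6)] If $\cL_1,\dots,\cL_{n-1}$ are nef over $\PP^1$, the form $(G,G')\mapsto -G\cdot G'\cdot\cL_1\cdots\cL_{n-1}$ on vertical divisors is positive semidefinite.
\end{enumerate}

The base change in (F5) is inverted by taking the quotient of a model by the $d$-th roots of unity, so we can rescale by any positive rational number. Thus a nontrivial $D$ can be \emph{normalized} to satisfy $\max D=0$ and $E(D)=-1$, without changing $M/J$ or $M/\|\cdot\|$.

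We first record how $\nu$ varies. Put $v(\Lambda,D;\lambda)=\Lambda^n\,\nu_{\Lambda,D}((\lambda,\infty))$.

\begin{lem}\label{lem:tails}
Let $D\in\cH(\Lambda)$ and $D'\in\cH(\Lambda')$, and let $\alpha>0$ and $\beta$ be rational. Suppose that $\Lambda'-\alpha\Lambda$ is zero or ample and that $\alpha D\le D'+\beta$. Then
\[
v(\Lambda',D';\alpha\lambda-\beta)\ge\alpha^nv(\Lambda,D;\lambda)\qquad\text{for all }\lambda .
\]
In particular, if $D\le D'\le0$ in $\cH(L)$, then $\|D'\|^2\le\|D\|^2+E(D)^2-E(D')^2$.
\end{lem}

\begin{proof}
For $m$ divisible, multiplication by a nonzero section of $m(\Lambda'-\alpha\Lambda)$ injects $\cF_D^{j}H^0(m\alpha\Lambda)$ into $\cF_{D'}^{j-m\beta}H^0(m\Lambda')$. Letting $m\to\infty$ gives the inequality at points of continuity, and hence everywhere by right continuity. In the last situation it shows that the second moment of $\nu_{L,D'}$ is at most that of $\nu_{L,D}$.
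\end{proof}

The next lemma is an algebraic form of familiar energy estimates; compare \cite{BBGZ}.

\begin{lem}\label{lem:energy}
Let $D,D'\in\cH(L)$. Put $G=D'-D$ and $I(D,D')=\langle G,D\rangle-\langle G,D'\rangle$.
\begin{enumerate}
\item We have $I(D,D')\ge0$ and
\[
\langle G,D'\rangle+\frac{I(D,D')}{n+1}\le E(D')-E(D)\le\langle G,D\rangle-\frac{I(D,D')}{n+1}.
\]
In particular $E$ is increasing.
\item If $D\le0$ and $s\in[0,1]$ is rational, then
\[
\langle-D,D\rangle\le(n+1)|E(D)|,\qquad I(D,sD)\le n(n+1)(1-s)^2|E(D)|.
\]
\item If $D\le D'\le0$, then
\[
|R(D')-R(D)|\le C\big(E(D')-E(D)\big)+C\sqrt{|E(D)|\,I(D,D')}.
\]
\item If $D\le0$, then $|M(D)-H(D)|\le C|E(D)|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_j=G\cdot(L+D)^{n-j}(L+D')^j/V$. By (F6), $e_0\ge\dots\ge e_n$. The average of these numbers is $E(D')-E(D)$, and $I(D,D')=e_0-e_n$. This proves (1).

If $D\le0$ and $D'=0$, the $e_j$ are nonnegative with sum $(n+1)|E(D)|$. This gives the first inequality of (2) and $I(D,0)\le(n+1)|E(D)|$. Looking at $e_j-e_{j+1}$, it also gives
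\begin{equation}\label{eq:dirichlet}
0\le -D^2\cdot L^j(L+D)^{n-1-j}/V\le(n+1)|E(D)|\qquad(0\le j<n).
\end{equation}
Now
\[
I(D,sD)=-(1-s)^2\sum_{j=0}^{n-1}D^2\cdot(L+sD)^j(L+D)^{n-1-j}/V,
\]
and $L+sD$ is a convex combination of $L$ and $L+D$. So \eqref{eq:dirichlet} gives the rest of (2).

For (3), use that $G\ge0$ and that $aL\pm K_X$ are nef, and then (F6):
\begin{align*}
|R(D')-R(D)|&\le a\sum_{j=0}^{n-1}G\cdot L\cdot(L+D)^{n-1-j}(L+D')^j/V\\
&\le an\,G\cdot L\cdot(L+D)^{n-1}/V\\
&=an\big(e_0-G\cdot D\cdot(L+D)^{n-1}/V\big).
\end{align*}
All $e_j$ are nonnegative, so $e_0\le(n+1)(E(D')-E(D))$. By the Cauchy--Schwarz inequality for the form in (F6) and by \eqref{eq:dirichlet}, the other term in the bracket is at most $\big((n+1)|E(D)|(e_0-e_1)\big)^{1/2}$. This proves (3). Its case $D'=0$ gives (4).
\end{proof}

\begin{exa}\label{ex:point}
Let $x\in X$, let $j\ge1$ and $u\ge a$ be integers, and put $D_{j,u}=-Z(\mathfrak m_x+(\tau^j))/u$. Since $aL$ is very ample, $D_{j,u}\in\cH(L)$. The ideal has multiplicity $j$, so
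\begin{equation}\label{eq:point}
\max D_{j,u}=0,\qquad E(D_{j,u})=-\frac{j}{(n+1)Vu^{n+1}}.
\end{equation}
For $j=1$ the model is the blow-up of a point, and $A_\cY$ is $n$ times the exceptional divisor. Hence $H(D_{1,a})=n/(Va^n)=n(n+1)a\,J(D_{1,a})$. Since $H\ge0$ on $\cH(L)$, Lemma \ref{lem:energy}(4) shows that $|\inf M/J|\le C$. By (F1), (F4) and (F5) this infimum is $\sigma(X,L)$. Thus
\begin{equation}\label{eq:sigmabound}
|\sigma(X,L)|\le C.
\end{equation}
\end{exa}

We come to the main construction.

\begin{prop}\label{prop:adjoint}
Let $t>0$ be rational with $L-tK_X$ ample, and let $B\in\cH(L-tK_X)$. There is a unique $P=P_t(B)\in\cH(L)$ such that, on some log smooth model $\cY$ carrying $B$ and $P$,
\begin{equation}\label{eq:zariski}
F:=B+tA_\cY-P\ge0\qquad\text{and}\qquad F\cdot(L+P)^n=0.
\end{equation}
It has the following properties.
\begin{enumerate}
\item If $D\in\cH(L)$ and $D\le B$, then $D\le P$.
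\item $\max P\le\max B$.
\item $\langle P-B,D\rangle\le tH(D)$ for all $D\in\cH(L)$, with equality for $D=P$.
\end{enumerate}
\end{prop}

\begin{proof}
We work over $\Aff^1$, on a log smooth model $\cY$ carrying $B$. Since $L-tK_X+B$ is semiample, we can choose an effective $\Gamma\sim_\QQ t^{-1}(L-tK_X+B)$ and a small rational $\epsilon>0$ such that $\Delta=\cY_{0,\red}-\epsilon\cY_0+\Gamma$ is a klt boundary. Then
\[
K_\cY+\Delta\sim_\QQ t^{-1}(L+B+tA_\cY),
\]
which is big over $\Aff^1$. The relative log canonical algebra of a klt pair with relatively big log canonical divisor is finitely generated \cite[Theorem 1.2]{BCHM}. Hence, for some divisible $r$, the base ideals $\fb_j$ of $jr(L+B+tA_\cY)$ satisfy $\fb_j=\fb_1^j$. They are invariant, and they are trivial away from $\cY_0$ because $L$ is ample.

Replace $\cY$ by a higher log smooth model on which $\fb_1$ is invertible. This adds an effective exceptional divisor to $A_\cY$ and does not change the spaces of sections. We obtain $B+tA_\cY=P+F$, where $P\in\cH(L)$ and $jrF$ is the fixed part of $|jr(L+P+F)|$ for all $j\ge1$.

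Let $q:\cY\to\cX$ be the birational morphism onto the relative ample model of $L+P$. If $F$ were not $q$-exceptional, then $q_*\cO(rF)\ne\cO_\cX$. For large $j$, Serre's theorems would give a section of $jr(L+P)+rF$ not vanishing along $rF$, contradicting the description of the fixed part. So $F$ is $q$-exceptional. For an effective vertical divisor this is equivalent to $F\cdot(L+P)^n=0$, and existence is proved.

Now let $P\in\cH(L)$ satisfy \eqref{eq:zariski}. The same relations then hold on every higher log smooth model. Suppose that $D\in\cH(L)$ and $D\le B+tA_\cY$ on such a model. Then $D-P$ is $q$-nef and $q_*(P-D)\ge-q_*F=0$. The negativity lemma \cite[Lemma 3.39]{KM} gives $D\le P$. This proves uniqueness and (1). For (2), compare coefficients along the strict transform of $X\times\{0\}$. For (3), intersect $P-B=tA_\cY-F$ with $(L+D)^n$.
\end{proof}

Let $k>\max\{n,2a\}$ be an integer and put
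\[
d_k=k^2-ak,\qquad \ell_k=(n+1)Vk^{2n+2}.
\]
By Kodaira vanishing and Castelnuovo--Mumford regularity with respect to $aL$, the bundle $d_kL$ has no higher cohomology and is globally generated.

\begin{defn}\label{def:level}
A \emph{flag ideal of level $k$} is an ideal
\[
\fa=\sum_{0\le j<\ell_k}\tau^j\,\fb(U_j)+(\tau^{\ell_k}),
\]
where $U_0\subseteq U_1\subseteq\cdots$ are subspaces of $H^0(X,d_kL)$ and $\fb(U_j)$ are their base ideals. Put $B_\fa=-Z(\fa)/k^2$. By (F2) and \eqref{eq:a},
\[
B_\fa\in\cH\big((1-a/k)L\big)\subset\cH(L)\cap\cH(L-K_X/k),
\]
so $P_\fa=P_{1/k}(B_\fa)$ is defined. An \emph{adjoint test configuration of level $k$} is a normalized base change of some $P_\fa$ that has reduced central fibre.
\end{defn}

By (F4) and (F5), its ratios $\DF/J$ and $\DF/\|\cdot\|$ equal the ratios $M/J$ and $M/\|\cdot\|$ of $P_\fa$.

\begin{prop}\label{prop:approx}
Let $D\in\cH(L)$ be normalized, and put $h=H(D)$. For every $k>\max\{n,2a\}$ there is a flag ideal $\fa$ of level $k$ such that $P=P_\fa$ satisfies $D\le P\le0$ and
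\[
E(P)\le E(D)+\frac{C(1+h)}k,\qquad M(P)\le M(D)+\frac{C(1+h)}k .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the ideal.} Put $m=k^2-2ak$ and $s=m/k^2=1-2a/k$. Write $D=-Z(\fb)/r$ as in (F2), and consider the multiplier ideal
\[
\fa=\mathcal J(\fb^{m/r})=\rho_*\cO_\cY\big(K_{\cY/X\times\PP^1}+\lceil mD\rceil\big),
\]
where $\cY$ is any high enough log smooth model. It is a flag ideal. Put $B=-Z(\fa)/k^2$. From the definition,
\[
-Z(\fa)\le K_{\cY/X\times\PP^1}+\cY_{0,\red}+mD=A_\cY+1+mD.
\]
Subadditivity \cite[Theorem 9.5.20]{Laz} gives $\fb^m\subset\mathcal J(\fb^m)\subset\fa^r$, so that $-Z(\fa)\ge mD$. Therefore
\begin{equation}\label{eq:sandwich}
D\le sD\le B\le0,\qquad B\le sD+\frac{A_\cY+1}{k^2}.
\end{equation}

We check that $\fa$ has level $k$. For $1\le i\le n$ we have
\[
(d_k-ia)L=K_X+mL+\big(a(k-i)L-K_X\big),
\]
and the last summand is ample. As $L+D$ is relatively nef, Nadel vanishing over $\Aff^1$ gives $H^i(X\times\Aff^1,\fa\otimes\cO((d_k-ia)L))=0$. By Castelnuovo--Mumford regularity over $\Aff^1$, the sheaf $\fa\otimes\cO(d_kL)$ is globally generated.

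It remains to see that $\tau^{\ell_k}\in\fa$. Write $\fa=\bigoplus_i\tau^i\fa_i$ with $\fa_0\subset\fa_1\subset\dots\subset\cO_X$, and let $j$ be least with $\fa_j=\cO_X$. If $j\ge1$, choose a zero $x$ of $\fa_{j-1}$. Then $\fa\subset\mathfrak m_x+(\tau^j)$, so $D\le B\le D_{j,k^2}$. Since $E(D)=-1$ and $E$ is increasing, \eqref{eq:point} gives $j\le\ell_k$.

Thus $B=B_\fa$, and $P=P_\fa$ satisfies $B\le P\le0$ by Proposition \ref{prop:adjoint}.

\emph{Step 2: comparison of $D$ and $B$.} Put $\delta=(h+1+4a^2n(n+1))/k^2$. By \eqref{eq:sandwich},
\[
\langle B-D,D\rangle\le\langle sD-D,D\rangle+\frac{h+1}{k^2}.
\]
Lemma \ref{lem:energy} bounds $\langle sD-D,D\rangle$ in two ways: by $2a(n+1)/k$, and by
\[
E(sD)-E(D)+I(D,sD)\le E(B)-E(D)+4a^2n(n+1)/k^2.
\]
Hence
\begin{equation}\label{eq:BD}
\langle B-D,D\rangle\le\frac{C(1+h)}k,\qquad \langle B-D,D\rangle\le E(B)-E(D)+\delta .
\end{equation}
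By Lemma \ref{lem:energy}(1), the second inequality implies $I(D,B)\le(n+1)\delta$.

\emph{Step 3: comparison with $P$.} Lemma \ref{lem:energy}(1) and Proposition \ref{prop:adjoint}(3) give
\[
E(P)-E(D)\le\langle P-D,D\rangle\le\frac hk+\langle B-D,D\rangle .
\]
With \eqref{eq:BD}, this proves the stated bound on $E(P)$, and also $E(P)-E(B)\le h/k+\delta$. The same two results give
\[
E(P)-E(B)\ge\langle P-B,P\rangle+\frac{I(B,P)}{n+1}=\frac{H(P)}k+\frac{I(B,P)}{n+1}.
\]
Consequently
\begin{equation}\label{eq:entropy}
H(P)\le h+k\delta-\frac{k\,I(B,P)}{n+1}.
\end{equation}
Apply Lemma \ref{lem:energy}(3) to $D\le B$ and to $B\le P$. Since $|E(B)|\le1$, we get
\[
R(P)-R(D)\le C\big(E(P)-E(D)\big)+C\sqrt\delta+C\sqrt{I(B,P)}.
\]
The last term is at most $kI(B,P)/(n+1)+(n+1)C^2/(4k)$, and the first of these summands cancels against the last term of \eqref{eq:entropy}. Both $k\delta$ and $\sqrt\delta$ are at most $C(1+h)/k$. Adding the estimates for $H$, $R$ and $\mu E$ finishes the proof.
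\end{proof}

\section{Applications}\label{sec:applications}

We now let $(X,L)$ vary. The algebraic closure of the function field of a complex variety is isomorphic to $\CC$ as an abstract field, so everything above applies to geometric generic fibres. We use three known results.

\begin{enumerate}
\item[(T1)] \emph{Fujita approximation} \cite[Theorem 3.3]{LM}. Let $G$ be a big $\QQ$-divisor on a projective variety of dimension $d$. Put $U_r=H^0(rG)$, and let $U_r^p\subset H^0(prG)$ be the span of the $p$-fold products. Then $\lim_p d!\dim U_r^p/(pr)^d$ tends to $\vol(G)$ as $r$ becomes large and divisible.
\item[(T2)] \emph{The Khovanskii--Teissier inequality} \cite[\S1.6]{Laz}. For nef $G,G'$ in dimension $n+1$,
\[
G^n\cdot G'\ge(G^{n+1})^{n/(n+1)}\vol(G')^{1/(n+1)}.
\]
By Fujita approximation this also holds when $G$ is nef and $G'$ is big.
\item[(T3)] \emph{Approximation of filtrations} (\cite{Sz}, \cite[\S3]{BJ1}). Consider a multiplicative, linearly bounded filtration of the section ring of an ample line bundle. The measures $\nu$ of the test configurations generated by its pieces of degree $m$ converge weakly, as $m$ becomes large and divisible, to the limit distribution of its rescaled jumping numbers.
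\end{enumerate}

The following lemma is a variant of the lower semicontinuity of plurigenera \cite{Ta}. Its proof is the induction of Siu and Kawamata \cite{Siu,Ka}, with a periodic twist as in \cite{Pa}.

\begin{lem}\label{lem:extension}
Let $W$ be a smooth variety, projective and surjective over a smooth affine curve $\Sigma$ with generic point $\eta$. Let $Y$ be a smooth component of a closed fibre, and let $Q$ be a semiample $\QQ$-divisor on $W$. Then
\[
\vol(K_Y+Q|_Y)\le\vol(K_{W_\eta}+Q|_{W_\eta}).
\]
\end{lem}

\begin{proof}
We may assume that $K_Y+Q|_Y$ is big. Choose $r$ such that $rQ$ is integral and free and $U=H^0(Y,r(K_Y+Q|_Y))\neq0$. Put
\[
G_j=j(K_W+Y)+\lfloor j/r\rfloor rQ+\Theta.
\]
Here $\Theta$ is so ample that, for $0\le i<r$, the divisor $G_i$ is very ample and all sections of $G_i|_Y$ extend to $W$. We claim that for $j=pr+i$ with $0\le i<r$, every element of $U^p\cdot H^0(Y,G_i)$ extends to a section of $G_j$.

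This holds for $j<r$. Assume it for $j=pr+i$. Let $f:W'\to W$ be a log resolution of $Y$ and of the base ideal $\fb$ of $G_j$, and let $Y'$ be the strict transform of $Y$. Write $f^*G_j=\Phi+Z$, where $\Phi$ is free and $\fb\cO_{W'}=\cO(-Z)$. By the inductive hypothesis, $\fb\cO_Y\supset\fb(U)^p$ and $\Phi|_{Y'}$ is big. Since $\Phi$ is nef, its top self-intersection on the fibre containing $Y'$ is positive. So $\Phi$ is big over $\Sigma$.

The divisor $Q_j=G_{j+1}-G_j-K_W-Y$ is $0$ or $rQ$. Kawamata--Viehweg vanishing gives $H^1(W',K_{W'}+\Phi+f^*Q_j)=0$. Thus all sections over $Y'$ of
\[
K_{W'}+Y'+\Phi+f^*Q_j=f^*G_{j+1}+\Xi-Z
\]
extend to $W'$. Here $\Xi=K_{W'}+Y'-f^*(K_W+Y)$ is $f$-exceptional, and $\Xi|_{Y'}=K_{Y'/Y}\ge0$. Pushing forward, we see that every section of $G_{j+1}|_Y$ vanishing along $\fb\cO_Y$ extends to $W$. The sections to be extended at step $j+1$ vanish along $\fb(U)^p$, so the claim follows.

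Restriction to $Y$ factors through a fibre of the locally free $\cO(\Sigma)$-module $H^0(W,G_{pr})$. Therefore
\[
\dim U^p\le h^0\big(W_\eta,\,pr(K_{W_\eta}+Q)+\Theta\big).
\]
Let $p\to\infty$ and apply (T1).
\end{proof}

\begin{prop}\label{prop:special}
Let $(\fX,L)\to\Sigma$ be a smooth projective family of polarized manifolds over a smooth curve, and let $o\in\Sigma$ be a closed point. Let $D\in\cH(L)$ be a test configuration of the geometric generic fibre. For small rational $t>0$ there are test configurations $P^t\in\cH(L)$ of $X_o$ such that, as $t\to0$,
\[
\limsup M(P^t)\le\DF(D),\qquad J(P^t)\to J(D),\qquad \|P^t\|\to\|D\|.
\]
\end{prop}

\begin{proof}
After a finite base change and shrinking around $o$, we may assume that $\Sigma$ is affine, that one integer $a$ satisfies \eqref{eq:a} on all fibres, and that $D$ lives on a log smooth model $\cY$ defined over $\CC(\Sigma)$. Add a constant so that $\max D=0$. Choose an integer $b>0$ with $D\ge-b$, and put $c=b+1$. The constants in $O(\cdot)$ may depend on these data, but not on $t$.

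\emph{Step 1: construction.} Put $\Lambda=L-tK_{\fX/\Sigma}$. On the generic fibre, $B=(1-at)D$ belongs to $\cH(\Lambda)$. For $m$ large and divisible, $\cR_m=H^0(\fX,m\Lambda)$ is locally free and commutes with base change. The submodules $\cF^\lambda\cR_m=\cR_m\cap\cF_B^\lambda$ are saturated. Hence they induce a multiplicative filtration of the spaces $H^0(X_o,m\Lambda)$ with the same jumping numbers as $\cF_B$. These lie in $[-mb,0]$ and include $0$.

Let $\fb_m$ be the base ideal on $\fX\times\Aff^1$ of $\sum_{-mb\le\lambda\le0}\tau^{-\lambda}\cF^\lambda\cR_m$. It contains $\tau^{mb}$, and on the generic fibre $-Z(\fb_m)/m=B$. On $X_o$ it defines
\[
B'=-Z(\fb_m\cO_{X_o\times\Aff^1})/m\in\cH(\Lambda),\qquad B'\ge-b,\quad\max B'=0.
\]
This is the normalization of the test configuration generated by the degree $m$ piece of the induced filtration. By (T3) we can fix $m$, depending on $t$, so that
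\begin{equation}\label{eq:close}
\int\big|v(\Lambda,B';\lambda)-v(\Lambda,B;\lambda)\big|\,d\lambda\le t^2 .
\end{equation}
Define $P=P^t=P_t(B')$, using Proposition \ref{prop:adjoint} on $X_o$.

\emph{Step 2: a lower bound.} The divisor $L-\Lambda/(1+at)$ is ample. So $B'/(1+at)-abt$ belongs to $\cH(L)$, and it is at most $B'$. Proposition \ref{prop:adjoint} gives
\[
\frac{B'}{1+at}-abt\le P\le0 .
\]
In particular $\max P=O(t)$, and $P+c\ge\frac12$ for small $t$. By Lemma \ref{lem:tails},
\begin{align*}
v(L,P;\lambda)&\ge(1+at)^{-n}\,v\big(\Lambda,B';(1+at)(\lambda+abt)\big),\\
v(\Lambda,B;\lambda)&\ge(1-at)^n\,v\big(L,D;\lambda/(1-at)\big).
\end{align*}
The function $v(L,D;\cdot)$ is bounded and monotone, so moving its argument by $O(t)$ changes it by $O(t)$ in $L^1[-c,0]$. With \eqref{eq:close} we obtain
\begin{equation}\label{eq:onesided}
\int_{-c}^0\big(v(L,D;\lambda)-v(L,P;\lambda)\big)_+\,d\lambda=O(t).
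\end{equation}
We have $\int_{-c}^0v(L,D;\lambda)\,d\lambda=V(E(D)+c)$, and likewise for $P$. Thus $E(P)\ge E(D)-O(t)$.

\emph{Step 3: an upper bound.} Let $\cY'$ be a log smooth model of $X_o$ on which \eqref{eq:zariski} holds for $B'$ and $P$. Consider
\begin{align*}
\cL&=L+D+c,& \cQ&=\Lambda+B+c&&\text{on }\cY,\\
\cP&=L+P+c,& \cQ'&=\Lambda+B'+c&&\text{on }\cY'.
\end{align*}
These divisors are nef by (F2), and they have positive top self-intersection. Put $\cK=K_{X_o}+A_{\cY'}$, so that $K_{\cY'/\PP^1}-\cK$ is effective. Then \eqref{eq:zariski} reads
\begin{equation}\label{eq:PQ}
\cP+F=\cQ'+t\cK,\qquad F\ge0,\qquad F\cdot\cP^n=0.
\end{equation}

Let $W\to\fX\times\PP^1$ be a log resolution of $\fb_m$ and of $X_o\times\PP^1$, and let $Y$ be the strict transform of the latter. The divisor $\Lambda-Z(\fb_m)/m+c$ is semiample on $W$. Apply Lemma \ref{lem:extension} with
\[
Q=t^{-1}\big(\Lambda-Z(\fb_m)/m+c\big)-K_{\PP^1}.
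\]
The volumes in that lemma do not change on passing to higher smooth birational models. Hence
\begin{equation}\label{eq:volumes}
\cP^{n+1}\le\vol(\cQ'+tK_{\cY'/\PP^1})\le\vol(\cQ+tK_{\cY/\PP^1}).
\end{equation}

On $\cY$ we have $\cQ=\cL-t(K_{X_\eta}+aD)$. The numbers
\[
w=\cL^{n+1},\qquad\gamma=\cL^n\cdot(K_{X_\eta}+aD),\qquad\kappa=\cL^n\cdot K_{\cY/\PP^1}
\]
do not depend on $t$. Define $x,y>0$ by $\cP^{n+1}=wx^{n+1}$ and $(\cQ')^{n+1}=wy^{n+1}$. By \eqref{eq:close} and (F3), $(\cQ')^{n+1}=\cQ^{n+1}+O(t^2)$. Using this for $y$, and \eqref{eq:volumes} with (T2) for $x$, we find
\begin{equation}\label{eq:xy}
y=1-\frac{t\gamma}w+O(t^2),\qquad x\le1+\frac{t(\kappa-\gamma)}w .
\end{equation}
Since $x^{n+1}=(E(P)+c)/(E(D)+c)$, Step 2 now shows that $x=1+O(t)$ and $E(P)=E(D)+O(t)$. Hence $J(P)\to J(D)$. Together with \eqref{eq:onesided} it also shows that $v(L,P;\cdot)\to v(L,D;\cdot)$ in $L^1[-c,0]$, so $\|P\|\to\|D\|$.

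Finally, by \eqref{eq:PQ}, (T2) and \eqref{eq:xy},
\[
t\,\cK\cdot\cP^n=\cP^{n+1}-\cP^n\cdot\cQ'\le wx^n(x-y)\le t\kappa+O(t^2).
\]
By (F4) and (F5),
\[
M(P)=\cK\cdot\cP^n/V+\mu(E(P)+c),\qquad \DF(D)=\kappa/V+\mu(E(D)+c).
\]
Therefore $M(P)\le\DF(D)+O(t)$.
\end{proof}

We next recall the reduction of Arezzo, Della Vedova and La Nave \cite{ADL}, in the form we need.

\begin{lem}\label{lem:snc}
Let $P\in\cH(L)$ be nontrivial and let $\eps>0$. There is a nontrivial snc test configuration whose ratios $\DF/J$ and $\DF/\|\cdot\|$ are within $\eps$ of $M(P)/J(P)$ and $M(P)/\|P\|$ respectively.
\end{lem}

\begin{proof}
By equivariant semistable reduction (\cite{KKMS}, \cite[Theorem 3.7]{ADL}), after a base change $P$ lives on a smooth model $\cY$ with reduced snc central fibre. Choose a vertical divisor $G$ on $\cY$ with $L+G$ relatively ample. For small rational $u>0$, the divisor $P_u=(1-u)P+uG$ defines an snc test configuration with $\DF(P_u)=M(P_u)$. As $u\to0$, the intersection numbers $M(P_u)$ and $J(P_u)$ converge to $M(P)$ and $J(P)$. Lemma \ref{lem:tails} shows that $\|P_u\|\to\|P\|$.
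\end{proof}

Let $(\fX,L)\to S$ be as in Theorem \ref{thm:open}, and let $T\to S$ be a morphism from a variety. A \emph{family of test configurations over $T$} is a flat projective equivariant polarized family over $T\times\Aff^1$ whose geometric fibres over $T$ are test configurations of the corresponding fibres of $\fX$. In large divisible degree, the weight spaces of the central fibres form vector bundles on $T$. So $\DF$ and $\nu$ are constant in such a family, and the size is bounded.

\begin{prop}\label{prop:list}
Let $(\fX,L)\to S$ be as in Theorem \ref{thm:open}, with fibres of dimension $n$, and let $a$ satisfy \eqref{eq:a} on all fibres. Fix $k>\max\{n,2a\}$ and $\eps>0$. There are finitely many morphisms $g_i:T_i\to S$ from varieties, and families of nontrivial snc test configurations over the $T_i$, with the following property. For every $s\in S(\CC)$ and every nontrivial adjoint test configuration of level $k$ of $X_s$, some member of these families lying over $s$ has the same ratios $\DF/J$ and $\DF/\|\cdot\|$ up to $\eps$.
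\end{prop}

\begin{proof}
We may assume that $S$ is reduced and connected. The spaces $H^0(X_s,d_kL)$ form a vector bundle on $S$. Chains of $\ell_k$ subspaces of its fibres are parametrized by a scheme $T$ of finite type over $S$. There is an ideal on $\fX_T\times\Aff^1$ that restricts at each point $z$ of $T$ to the corresponding flag ideal $\fa_z$.

Let $Z\subset T$ be an irreducible closed subvariety. By Noetherian induction, it suffices to find a variety $Z'$ dominating $Z$ over which either all $P_{\fa_z}$ are trivial, or a single family of snc test configurations approximates all of them as required.

Over the geometric generic point of $Z$, Proposition \ref{prop:adjoint} gives a log smooth model $\cY$, divisors $B_\fa$, $P_\fa$, $F$ satisfying \eqref{eq:zariski}, and the morphism $q$ onto the normal ample model of $L+P_\fa$. If $P_\fa$ is nontrivial, choose also an snc test configuration by Lemma \ref{lem:snc}. These data are defined over a finite extension of $\CC(Z)$, so they spread out over a variety $Z'$ dominating $Z$. After shrinking $Z'$ we may assume the following.
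\begin{itemize}
\item The models are fibrewise log smooth, and the components of their central fibres are smooth over $Z'$.
\item On each fibre $\fa_z\cO_{\cY_z}=\cO(k^2B_z)$ and $B_z+A_{\cY_z}/k=P_z+F_z$, with $F_z\ge0$.
\item The ample models form a family of normal test configurations, each $q_z$ is birational, and $L+P_z$ is the pull-back of the polarization by $q_z$.
\item The chosen snc test configuration, if any, extends to a family of snc test configurations.
\end{itemize}
Intersection numbers are constant on $Z'$, so $F_z\cdot(L+P_z)^n=0$. Uniqueness in Proposition \ref{prop:adjoint} gives $P_z=P_{\fa_z}$. The invariants $M$ and $\nu$ of $P_z$ are constant, as are the invariants of the snc family. So $Z'$ has the required property.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:effective}]
Write $\sigma=\sigma(X,L)$, and choose a normalized $D$ with $M(D)\le\sigma+1/k$. By \eqref{eq:sigmabound} and Lemma \ref{lem:energy}(4), $H(D)\le C$. Proposition \ref{prop:approx} gives $P=P_\fa$ with $\max P=0$ and
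\[
1-C/k\le J(P)\le1,\qquad M(P)\le\sigma+C/k.
\]
For $k$ larger than a constant depending on $n$ and $a$, we have $J(P)\ge\frac12$. Using \eqref{eq:sigmabound} again, we get $M(P)/J(P)\le\sigma+C/k$ after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Matsusaka's theorem \cite{Ma}, all polarized manifolds with Hilbert polynomial $\chi$ occur as fibres of one smooth projective family over a scheme of finite type. One integer $a$ satisfies \eqref{eq:a} on all its fibres. Choose $k$ so that the error in Theorem \ref{thm:effective} is at most $\eps/2$, and apply Proposition \ref{prop:list} with $\eps/2$. Every fibre then has a test configuration with $\DF/J\le\sigma+\eps$ in one of finitely many snc families. Let $N$ bound the size in these families.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
We may assume that $S$ is connected. Let $c\in\mathbb R$, and let $o$ be a closed point in the Zariski closure of $\{\sigma\le c\}$. Fix $\eps>0$. As in the previous proof, Theorem \ref{thm:effective} and Proposition \ref{prop:list} cover $\{\sigma\le c\}$ by finitely many sets $g_i(T_i)$, where $T_i$ carries a family of nontrivial snc test configurations with $\DF/J\le c+\eps$. The point $o$ lies in the closure of one of these constructible sets.

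If $o\in g_i(T_i)$, then $\sigma(X_o,L_o)\le c+\eps$. Otherwise, choose a smooth curve $\Sigma\to S$ passing through $o$ whose generic point maps into $g_i(T_i)$. Its geometric generic point lifts to $T_i$, so the geometric generic fibre has a nontrivial normal test configuration with $\DF/J\le c+\eps$. Since $\sigma=\inf M/J$, Proposition \ref{prop:special} gives $\sigma(X_o,L_o)\le c+\eps$ again. As $\eps$ is arbitrary, $\{\sigma\le c\}$ is closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
In the family given by Matsusaka's theorem, the closed sets $\{\sigma\le1/j\}$, for $j=1,2,\dots$, form a descending chain. This chain stabilizes, so there is $\delta>0$ such that $\sigma\le\delta$ implies $\sigma\le0$. Take $N=N(\chi,\delta)$. If $\sigma>0$, then $\DF>\delta J$ for every nontrivial test configuration. If $\sigma\le0$, Theorem \ref{thm:main} gives a nontrivial snc test configuration of size at most $N$ with $\DF\le\delta J$.
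\end{proof}

It remains to treat Donaldson's normalization.

\begin{proof}[Proof of Theorem \ref{thm:calabi}]
By (F1), (F4) and (F5), we may compute $\Psi$ with $M$ in place of $\DF$. If $(X,L)$ is $K$-unstable, choose a normalized $D$ with $M(D)<0$ and $-M(D)/\|D\|\ge\Psi-1/k$. Lemma \ref{lem:energy}(4) gives $H(D)\le C$ and $|M(D)|\le C$. Let $P$ be given by Proposition \ref{prop:approx}. For $k$ larger than a constant depending on $n$ and $a$, we have $J(P)\ge\frac12$, so $\|D\|$ and $\|P\|$ are at least $c_n/2$. Lemma \ref{lem:tails} gives $\|P\|^2\le\|D\|^2+C/k$. Enlarging $C$ at each step, we obtain
\[
\frac{-M(P)}{\|P\|}\ge\frac{-M(D)}{\|P\|}-\frac Ck\ge\frac{-M(D)}{\|D\|}-\frac{C}k .
\]
This proves (1). Statement (2) follows from (1), Matsusaka's theorem and Proposition \ref{prop:list}, as in the proof of Theorem \ref{thm:main}.

Finally, let $c>0$ and $\eps>0$. In any smooth projective family, (1) and Proposition \ref{prop:list} cover $\{\Psi\ge c\}$ by finitely many sets $g_i(T_i)$, where $T_i$ carries a family with $-\DF/\|\cdot\|\ge c-\eps$. As in the proof of Theorem \ref{thm:open}, Proposition \ref{prop:special} gives $\Psi\ge c-\eps$ on the closures of these sets. Letting $\eps\to0$ shows that $\{\Psi\ge c\}$ is Zariski closed.
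\end{proof}

\end{document}
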